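# Proof that the AT transition survives for σ > 2/3 in the diluted Heisenberg spin glass of large connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of the power-law diluted Heisenberg spin glass in a random field have suggested that its de Almeida–Thouless (AT) field vanishes as $h_{\rm AT}^2\sim 2/3-\sigma$, where the bond probability decays as $r^{-2\sigma}$. We prove that this does not happen when the mean coordination number is large but finite. For every $1/2<\sigma<1$, any number of spin components and every temperature below the mean-field $T_c$, the spin glass susceptibility grows as $N^{1-o(1)}$ in a range of fields that does not depend on $\sigma$. For Heisenberg spins at $T>(\sqrt3/2)T_c$, this range extends up to the mean-field AT line.

## I. Introduction

Whether a spin glass has a transition in a field is a standard test of replica symmetry breaking. In mean-field theory it does, on the AT line [1]. For unit spins with $m$ components in a Gaussian random field [2], this line behaves near $T_c$ as

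$$(h_{\rm AT}/T_c)^2\simeq A\,(1-T/T_c)^3,\qquad A=4m/(m+2).\tag{1}$$

Bray and Roberts [3] found no stable fixed point for this transition below six dimensions. Moore and Bray [4] argued that the line disappears there, and Parisi and Temesvári [5] disputed this.

The question is often studied on a ring with power-law bonds, where $\sigma=2/3$ corresponds to six dimensions. Simulations of Ising spins reached opposite conclusions [6,7]. Vedula, Moore and Sharma [8] simulated diluted Heisenberg spins at fixed $T/T_c$. They extrapolated the AT field to zero at $\sigma=0.671\pm0.002$.

There are rigorous results for Ising spins. Mean-field behavior holds locally when the interaction range [9] or the dimension [10] is large. For the fully connected Gaussian ring, Franz [11] proved a transition in a field for $\sigma$ up to slightly above $2/3$. Franz, Parisi and Ricci-Tersenghi [12] extended this to all $\sigma<1$, and announced a paper on the diluted case.

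Refs. [11,12] are the closest earlier work. They give $\chi_{\rm SG}\propto N$ at sufficiently low temperature, but do not locate the phase boundary. They rely on Pei's theorem that the free energy is concave in the bond variances, proved with gauge transformations that exchange any two configurations. Heisenberg spins have no such symmetry.

Here we treat vector spins on the diluted ring, at every temperature below the mean-field $T_c$. In a window of temperatures we reach the mean-field AT line. The price is a large coordination number and a factor $N^{-o(1)}$ in the bound on $\chi_{\rm SG}$.

The proof passes from scale to scale, as in Dyson's work [13]. A weak auxiliary field makes the overlaps of all windows nearly increasing functions of one common variable, so their fluctuations cannot cancel when windows are merged. This synchronization idea is due to Panchenko [14] and Mourrat [15]; see also [16]. The new step is to measure the fluctuations with an observable of a single replica. Its free-energy cost is large enough to survive the removal of the auxiliary field, and no concavity is needed.

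Section II gives the model and the theorem. Section III constructs the observable. Section IV relates successive scales and treats the first one, and Sec. V completes the proof. Section VI summarizes.

## II. Model Hamiltonian

Unit vectors $S_i\in\mathbb R^m$ lie on a ring of $N$ sites, with

$$\mathcal H=-\sum_{i<j}J_{ij}\,S_i\cdot S_j-h\sum_i g_i\cdot S_i .\tag{2}$$

The $g_i$ are independent standard Gaussian vectors. Let $r_{ij}=(N/\pi)\sin(\pi|i-j|/N)$. Bonds are present independently, with probabilities given by

$$p_{ij}/(1-p_{ij})=(\ell/r_{ij})^{2\sigma},\qquad \ell\ge1 .\tag{3}$$

This is an independent-bond version of the model of Ref. [8]. Imposing the power law on the odds keeps $p_{ij}<1$.

The mean coordination number $z=\sum_{j\neq i}p_{ij}$ is of order $\ell$. On a bond that is present, $J_{ij}$ is Gaussian with mean zero and variance $1/z$. Otherwise $J_{ij}=0$. We write $V_{ij}=p_{ij}/z$ for the variance of $J_{ij}$.

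A *window* is a set of consecutive sites. For distinct $i,j$ in a window of length $R$,

$$V_{ij}\ge cR^{-2\sigma}\qquad\text{if }R^{2\sigma}\ge\ell .\tag{4}$$

Brackets denote thermal averages, and $\mathbb E$ averages over all randomness, including replicas. Matrix norms are Frobenius norms unless marked otherwise. The susceptibility is

$$\chi_{\rm SG}=\frac1{mN}\sum_{i,j}\mathbb E\,\big\|\langle S_iS_j^{\sf T}\rangle-\langle S_i\rangle\langle S_j\rangle^{\sf T}\big\|^2 .$$

Throughout, $\beta=1/T$, and $T_c=1/m$ is the mean-field critical temperature. Put $\phi(H)=\ln\int e^{H\cdot S}dS$, with $dS$ the uniform probability measure. We say that $(T,h)$ is *below the mean-field AT line* [2] if every solution of

$$mq=\mathbb E|\nabla\phi(H)|^2,\qquad H\sim\mathcal N\big(0,\beta^2(q+h^2)\mathbb 1\big),\tag{5}$$

satisfies $\beta^2\,\mathbb E\|\nabla^2\phi(H)\|^2>m$.

**Theorem.** *Let $m\ge1$, $0<T<T_c$ and $h>0$. Put $\theta=1-T/T_c$, and assume one of the following.*

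*(a) $h<h_0$, where $h_0^2=\mathbb E\big(\theta|Z|/(2m)-1\big)_+^2$ and $Z$ is a standard Gaussian.*

*(b) $(T,h)$ is below the mean-field AT line, $m\le3$, and $\beta<\beta_m$, where $\beta_1=\infty$, $\beta_2^2=8$ and $\beta_3^2=12$.*

*Let $\sigma$ range over a compact subset of $(1/2,1)$. There are $\ell_0$ and $C$, independent of $\sigma$ in this subset, such that for every $\ell\ge\ell_0$ and all large $N$,*

$$\chi_{\rm SG}\ge N\exp\big[-C(\ln\ln N)^2\big].\tag{6}$$

At the same $\ell$ and $h$, $\chi_{\rm SG}$ is bounded at high temperature (supplementary material, Sec. II). The theorem therefore gives a transition in a field.

Below, $c$ and $C$ are positive constants that may change from line to line. They depend only on $m$, $T$, $h$ and the compact set of $\sigma$.

## III. Overlaps and susceptibilities

The overlap of two replicas in a window $I$ of length $R$ is the matrix $x_{12}=R^{-1}\sum_{i\in I}S_i^1(S_i^2)^{\sf T}$. Let $\mathcal K$ be the set of positive semidefinite $m\times m$ matrices of trace at most one.

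### A. A weak cascade field

Let $w_\alpha$, $\alpha\in\mathbb N^n$, be a Ruelle cascade with parameters $\zeta_u=u/(n+1)$, $1\le u\le n$. Attach independent standard Gaussian vectors $y_i^{\alpha|u}\in\mathbb R^m$ to the vertices of its tree. Give $(S,\alpha)$ the weight

$$w_\alpha\exp\Big[-\beta\mathcal H+W+\sqrt\tau\sum_i\sum_{u=1}^n y_i^{\alpha|u}\cdot S_i\Big],\tag{7}$$

where $W$ is a bounded function of $(S,J,g)$. By Jensen's inequality, the cascade field raises the mean log partition function by an amount between $0$ and $Nn\tau/2$.

We use the following standard description of cascades [17,18]. Let $X_n(y^1,\dots,y^n)$ be the log partition function of the spins on one branch, and set $X_{u-1}=\zeta_u^{-1}\ln\mathbb E_{y^u}e^{\zeta_uX_u}$. Let $u_{12}$ be the number of levels shared by two replicas.

* The tree formed by the replicas is independent of $(J,g)$, and $u_{12}$ is uniform on $\{0,\dots,n\}$.
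* With probability $1/2$, $u_{13}$ is a copy of $u_{12}$. Otherwise it is an independent uniform variable.
* Given the tree, the fields are drawn level by level, independently on distinct branches. The density of $y^u$ relative to the Gaussian law is $e^{\zeta_u(X_u-X_{u-1})}$. The spins are then drawn from their Gibbs measure.

In particular, $(u_{12},u_{13})$ is independent of $J$, $g$ and the fields and spins of replica 1.

Let $M_u$ and $\mathcal C_u$ be the mean and covariance of $(S_i^1)_{i\in I}$ given $J,g,y^1,\dots,y^u$. An overbar denotes the average over $u\in\{0,\dots,n\}$. Define

$$Q_u=\frac1R\sum_{i\in I}M_{u,i}M_{u,i}^{\sf T}\in\mathcal K,\qquad q_u=\operatorname{tr}Q_u,\qquad \Delta_I^2=\overline{\|Q-\bar Q\|^2},$$

and put $\varepsilon_I^2=\mathbb E\|x_{12}-Q_{u_{12}}\|^2$.

**Lemma 1.** *If $\tau R\ge1$, then $\varepsilon_I^2\le Cn^{-1/3}$. Moreover, for $u<v$,*

$$\|Q_v-Q_u\|\le q_v-q_u+e_{uv},\tag{8}$$

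*where $e_{uv}\ge0$, and $e^2=(n+1)^{-2}\sum_{u<v}e_{uv}^2$ satisfies $\mathbb Ee^2\le Cn^{-1/3}$.*

A related estimate for a single level is Lemma 7 of Ref. [11].

*Proof.* Regard $X_u$ as a function of the accumulated field in $I$. Its gradient is $\sqrt\tau M_u$. Write its Hessian as $\tau\mathsf H_u$. A subscript $u$ on an average means conditioning on $J$, $g$ and the first $u$ levels. Differentiating the recursion gives

$$\mathsf H_n=\mathcal C_n,\qquad \mathsf H_u=\mathbb E_u\mathsf H_{u+1}+\zeta_{u+1}\operatorname{Cov}_u(M_{u+1}).$$

Hence $\zeta_{u+1}\mathcal C_u\preceq\mathsf H_u\preceq\mathcal C_u\preceq R\,\mathbb 1$. Gaussian integration by parts in the coordinates belonging to $I$ gives

$$\operatorname{Cov}_u(M_{u+1},y^{u+1})=\sqrt\tau\,\mathsf H_u,\qquad \operatorname{Cov}_u(y^{u+1})=\mathbb 1+\zeta_{u+1}\tau\mathsf H_u\preceq(1+\tau R)\mathbb 1 .$$

Applying Cauchy–Schwarz to each component of $M_{u+1}$, we get

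$$\tau\|\mathsf H_u\|^2\le(1+\tau R)\,R\,(\mathbb E_uq_{u+1}-q_u).$$

Put $c_u=\mathbb E\|\mathcal C_u\|^2/R^2\le1$. Summing over $u$ gives $\sum_{u<n}\zeta_{u+1}^2c_u\le2$. Use $c_u\le1$ for $u<n^{2/3}$ and for $u=n$, and Cauchy–Schwarz for the other levels. This gives $\overline{\sqrt{c_u}}\le Cn^{-1/3}$.

Given $u_{12}=u$ and the shared fields, the two replicas are independent with mean $M_u$. Each entry of $x_{12}-Q_u$ therefore has conditional second moment at most $C\|\mathcal C_u\|/R$. Thus

$$\varepsilon_I^2\le C\,\overline{\sqrt{c_u}} .\tag{9}$$

Finally, put $\delta=M_v-M_u$. Then $Q_v-Q_u$ is the positive matrix $R^{-1}\sum_i\delta_i\delta_i^{\sf T}$ plus cross terms between $\delta$ and $M_u$. The cross terms have mean square at most $C\sqrt{c_u}$, because $\operatorname{Cov}_u\delta\preceq\mathcal C_u$. The norm of a positive matrix is at most its trace, which gives (8). ∎

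When $W$ is translation invariant, averages depend only on the length of the window. We then use that length as the subscript.

**Lemma 2.** *If $W$ is translation invariant, $n\geq2$, $\tau R\ge1$ and $R\le L\le N$, then*

$$\mathbb E\Delta_R\le C\sqrt{\ln n}\,\big(\mathbb E\Delta_L+R/L+n^{-c}\big).$$

*Proof.* Let $\varphi(t)=\sqrt{t(1-t)}$, and define

$$\gamma_u=(n+1)\Big[\varphi\Big(\frac u{n+1}\Big)-\varphi\Big(\frac{u+1}{n+1}\Big)\Big],\qquad \mathcal L(q)=\overline{\gamma q}.$$

Then $\bar\gamma=0$ and $\overline{\gamma^2}\le C\ln n$. Write $\operatorname{sd}$ for the standard deviation over $u$.

On an increasing unit step, $\mathcal L$ equals $\operatorname{sd}$. The triangle inequality therefore gives $\operatorname{sd}(q)\le\mathcal L(q^*)$, where $q^*$ is the increasing rearrangement of $q$.

Suppose the sets $\{q>t\}$ and $\{q^*>t\}$ differ in $2d$ places. Then at least $d^2$ pairs $u<v$ have $q_u>t\ge q_v$. Integrating over $t\in[0,1]$ and using (8),

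$$\overline{(q-q^*)^2}\le\overline{|q-q^*|}\le2\Big[(n+1)^{-2}\sum_{u<v}(q_u-q_v)_+\Big]^{1/2}\le2\sqrt e .$$

Equation (8) also gives $\Delta_I\le\operatorname{sd}(q)+e$. Together these show that

$$\mathbb E\Delta_R\le\mathbb E\mathcal L(q^{(R)})+C\sqrt{\ln n}\;n^{-c}.$$

Up to $O(R/L)$, the sequence $q^{(L)}$ is an average of sequences $q^{(R)}$ of disjoint subwindows. Since $\mathcal L$ is linear and $\mathcal L(q^{(L)})\le C\sqrt{\ln n}\,\Delta_L$, the lemma follows. ∎

### B. Measuring the spread with one replica

Let $R$ be large, with $R^{2\sigma}\ge\ell$. Set

$$\eta=\eta_R=R^{-(1-\sigma)/20},\qquad \lambda_R=R^{-(3\sigma-1)/2}.$$

Let $\kappa$ be a fixed smooth even probability density, rescaled to have support $|J|\le\eta/\sqrt z$. Let $\rho$ be the Gaussian density of variance $1/z$, and put $\psi_{ij}=-\kappa'/(\beta p_{ij}\rho)$. Since $\psi_{ij}(0)=0$, every Lipschitz function $\Theta$ satisfies

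$$\mathbb E[\psi_{ij}(J_{ij})\Theta(J_{ij})]=\beta^{-1}\int\kappa\,\Theta' .\tag{10}$$

By (4), $|\psi_{ij}'|\le CR^{2\sigma}\eta^{-3}$ within a window. Define

$$B_I=\frac1{R^2}\sum_{i\ne j\in I}\big[(S_i\cdot S_j)^2-\psi_{ij}(J_{ij})\,S_i\cdot S_j\big],\qquad G_I=\frac1R\sum_{i\in I}\Big[S_iS_i^{\sf T}-\frac{S_ig_i^{\sf T}}{\beta h}\Big],$$

$$v_I=\big(B_I-\min\{\|G_I\|^2,1\}\big)_+,\qquad O_I=\min\{1,\sqrt{v_I},\,v_I/\eta\}.$$

These depend on one spin configuration and on the physical disorder. They do not involve the cascade.

**Lemma 3.** *Suppose $W$ is $\eta$-Lipschitz in each $J_{ij}$ and each $g_i$. For every $n\ge0$,*

$$\mathbb E\|G_I-\bar Q\|^2\le C(\eta+\varepsilon_I),\qquad \mathbb E|O_I-\Delta_I|\le C(\eta+\varepsilon_I)^{1/4}.$$

*Proof.* Let $(Y,f(x))$ be either $(B_I,\|x\|^2)$ or $(G_I^{\mu\nu},x^{\mu\nu})$. Evaluate $Y$ on replica 1, and put $f_{1a}=f(x_{1a})$. Take either $\Phi=Y$ and $l=1$, or $\Phi=f_{12}$ and $l=2$. We claim that

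$$\mathbb E[Y\Phi]=\mathbb E\Big[\Phi\Big(l f_{1,l+1}-\sum_{a=2}^l f_{1a}\Big)\Big]+O(\eta)(1+\mathbb E|\Phi|).\tag{11}$$

For $G_I$ this is integration by parts in $g_i$, as in Ref. [19]. Derivatives of $W$ contribute $O(\eta)\mathbb E|\Phi|$, and derivatives of $\Phi$ contribute $O(1/R)$.

For $B_I$, fix a pair $i,j$ and put $s^a=S_i^a\cdot S_j^a$. As a function of $J_{ij}$, $\Phi$ has derivative and oscillation at most $CR^{2\sigma-2}\eta^{-3}\le\eta$. Apply (10) to $\Theta=\langle s^1\Phi\rangle$, for which

$$\beta^{-1}\Theta'=\Big\langle s^1\Phi\Big(\sum_{a\le l}s^a-l\,s^{l+1}\Big)\Big\rangle+O(\eta)(1+\langle|\Phi|\rangle).$$

In (10), $J_{ij}$ has law $\kappa$, and we must restore its true law. Compare both with $J_{ij}=0$. The Gibbs density changes by a factor $e^{O(|J_{ij}|)}$, so the error is at most $C(\eta+p_{ij}z^{-1/2})(1+\mathbb E|\Phi|)$.

The average of $p_{ij}z^{-1/2}$ over pairs in $I$ is at most $\min\{z^{-1/2},\sqrt z/R\}\le R^{-1/2}\le\eta$. Also $R^{-2}\sum_{i,j}s^1s^a=\|x_{1a}\|^2$. The term $a=1$ cancels the first term of $B_I$, and (11) follows.

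The first case of (11) gives $\mathbb EY^2\le C$. The two cases together give

$$\mathbb EY^2=\mathbb E[Yf_{12}]+O(\eta)=2\,\mathbb E[f_{12}f_{13}]-\mathbb Ef_{12}^2+O(\eta).$$

Replace $f_{1a}$ by $f(Q_{u_{1a}})$, at a cost $O(\varepsilon_I)$, and average over $(u_{12},u_{13})$. The middle expression becomes $\mathbb E[Y\,\overline{f(Q)}]$. The last becomes $\mathbb E[\overline{f(Q)}^{\,2}]$. Therefore

$$\mathbb E\big(Y-\overline{f(Q)}\big)^2\le C(\eta+\varepsilon_I).$$

Since $\Delta_I^2=\overline{\|Q\|^2}-\|\bar Q\|^2\le1$, we get $\mathbb E|v_I-\Delta_I^2|\le C(\eta+\varepsilon_I)^{1/2}$. Finally, $|O_I-\Delta_I|\le\eta+|v_I-\Delta_I^2|^{1/2}$. ∎

## IV. Scaling analyses

The quantity we follow is the free-energy cost of suppressing $O_I$ in the physical model (2):

$$s(R)=-\frac1{N\lambda_R}\,\mathbb E\ln\Big\langle\exp\Big(-\lambda_R\sum_{|I|=R}O_I\Big)\Big\rangle .$$

The sum runs over all $N$ translates of the window.

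To estimate $s(L)$, use (7) with

$$W=-\mu\sum_{|I|=L}O_I,\qquad 0\le\mu\le\lambda_L,\qquad n=\lceil1/\eta_L\rceil,\qquad\tau=2L^{-\sigma},$$

and denote its averages by $\mathbb E_\mu$. A site or a bond belongs to at most $L$ windows. The Lipschitz constants of $W$ are therefore at most $C\lambda_LL^{2\sigma-1}\eta_L^{-4}\le\eta_L$, and Lemma 3 applies.

The derivative in $\mu$ of the mean log partition function per spin is $-\mathbb E_\mu O_L$. Integrate this over $\mu$ and then remove the cascade. Since $n\tau/\lambda_L\le CL^{-c}$, Lemmas 1 and 3 give

$$s(L)\ge\min_\mu\mathbb E_\mu\Delta_L-CL^{-c}.\tag{12}$$

This is where $\sigma<1$ is essential: it leaves room for $n\tau\ll\lambda_L\ll L^{1-2\sigma}$.

We also need to carry information from the physical model into the perturbed one. For any $\Xi(S,J,g)$, Jensen's inequality and $-\mu N\le W\le0$ give

$$\mathbb E_\mu\Xi\le\mathbb E\ln\langle e^{\Xi}\rangle+N(\mu+n\tau/2),\tag{13}$$

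where the bracket refers to (2).

### A. From one scale to the next

**Proposition 1.** *If $R$ is large, $R^{2\sigma}\ge\ell$, $L\le N$ and $L^\sigma/2\le R\le2L^{\sqrt\sigma}$, then*

$$s(L)\ge\frac{c\,s(R)}{\sqrt{\ln L}}-CL^{-c}.$$

*Proof.* Take $\Xi=-\lambda_R\sum_{|I|=R}O_I$ in (13). Since $(\lambda_L+n\tau)/\lambda_R\le CL^{-c}$, we obtain $\mathbb E_\mu O_R\ge s(R)-CL^{-c}$.

We have $\tau R\ge1$ and $\eta_L\le\eta_R$, so Lemmas 1 and 3 give the same bound for $\mathbb E_\mu\Delta_R$. Lemma 2 and (12) finish the proof. ∎

### B. The first scale

Fix a large integer $K$ and put $b=\lfloor\ell/\sqrt K\rfloor$. Cut the ring into arcs of $K$ blocks, each block having $b$ sites. The fewer than $Kb$ leftover sites are negligible. Define a stochastic matrix on the blocks of an arc by

$$U_{kk'}\propto\sum_{j\in\mathbb Z}\Big(1+\big|(k-k'+jK)/\sqrt K\big|^{2\sigma}\Big)^{-1}.$$

It is symmetric and cyclic. It is also positive semidefinite, because $(1+|x|^{2\sigma})^{-1}$ is a mixture of the positive definite functions $e^{-t|x|^{2\sigma}}$.

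Write $\operatorname{av}$ for the average over $k$. For families of matrices, put $(r,r')_U=\operatorname{av}\operatorname{tr}[r_k^{\sf T}(Ur')_k]$ and $|r|_U^2=(r,r)_U$. Then

$$\|\operatorname{av}r_k\|^2\le\operatorname{av}\|(Ur)_k\|^2\le|r|_U^2\le\operatorname{av}\|r_k\|^2 .\tag{14}$$

Set $V'_{ij}=U_{kk'}/b$ when $i$ and $j$ lie in blocks $k$ and $k'$ of one arc, and $V'_{ij}=0$ otherwise. Riemann summation gives $N^{-1}\sum_{i,j}|V_{ij}-V'_{ij}|=o(1)$. In this subsection $o(1)$ refers to the limits $N\to\infty$, $\ell\to\infty$, $K\to\infty$, in that order. The constants $c,C$ do not depend on $K$.

We use the Parisi formula for convex vector spin models [20], in its form with self-overlap correction [21,22]. An arc is such a model once one spin from each block is grouped into a single vector. The statement we need is as follows.

Let $\mathcal Y(S)$ be a centered Gaussian process with covariance $Kb\,[\frac12\beta^2|x_{12}|_U^2+\operatorname{av}\operatorname{tr}(\Lambda_kx_{12,k})]$, where $\Lambda_k\succeq0$. Let the $f_k$ be continuous functions on the sphere. Then

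$$\lim_{b\to\infty}\frac1{Kb}\mathbb E\ln\!\int\! e^{\mathcal Y-\frac12\operatorname{Var}\mathcal Y+\sum_if_{k(i)}(S_i)}\prod_idS_i=\inf_\pi\Big\{\operatorname{av}\Psi\big(\beta^2(U\pi)_k+\Lambda_k;f_k\big)+\frac{\beta^2}4\int_0^1|\pi|_U^2\,dt\Big\}.\tag{15}$$

The infimum is over increasing step paths $\pi:[0,1]\to\mathcal K^K$.

To define $\Psi(\Sigma;f)$, let $\Sigma$ take the values $\Sigma_0\preceq\dots\preceq\Sigma_j$, with jumps at $t_1<\dots<t_j$. Let $H=H_0+\dots+H_j$ be a sum of independent Gaussian vectors whose partial sums have covariances $\Sigma_0,\dots,\Sigma_j$. Start from $\ln\int e^{H\cdot S-S^{\sf T}\Sigma_jS/2+f(S)}dS$. Apply $X\mapsto t_i^{-1}\ln\mathbb E_{H_i}e^{t_iX}$ for $i=j,\dots,1$, and average over $H_0$. Equivalently, $\Psi$ is the mean log partition function of one spin in a cascade field. It is Lipschitz in $\int_0^1\|\Sigma\|\,dt$ and in $\sup|f|$.

For $d\in\mathcal K^K$ with unit traces, take $\Lambda_k=\beta^2h^2\mathbb 1$ and $f_k=\frac12\beta^2S^{\sf T}(Ud)_kS$. Let $P(\pi,d)$ be the expression in braces in (15), plus $\frac12\beta^2h^2-\frac14\beta^2|d|_U^2$. Define

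$$F(d)=\inf_\pi P(\pi,d),\qquad F_{\rm RS}(d)=\min_{\pi\text{ constant}}P(\pi,d),\qquad F_*=\max_dF(d).$$

**Lemma 4.** *Under (a) or (b) there is $c_0>0$, independent of $U$, such that for every $d$,*

$$\max\{F_{\rm RS}(d)-F(d),\;F_*-F(d)\}\ge c_0 .$$

We prove this in the next subsection.

**Proposition 2.** *Under (a) or (b), $s(b)\ge c$ when $K$, then $\ell$, then $N$ are large enough.*

*Proof.* Let $G=(G_k)$ be the matrices $G_I$ of the blocks of an arc. Put

$$\Xi=-\sum_{i<j}\Big[V_{ij}(S_i\cdot S_j)^2-\frac{J_{ij}}\beta S_i\cdot S_j\Big]+Kb\sum_{\rm arcs}\max_{r\in\mathcal K^K}\Big[(r,G)_U-\tfrac12|r|_U^2\Big].$$

We first show that, for a small fixed $\lambda>0$,

$$N^{-1}\mathbb E\ln\langle e^{\lambda\Xi}\rangle\le-c\lambda+o(1).\tag{16}$$

In both partition functions in this ratio, replace each $J_{ij}$ by a Gaussian of variance $V_{ij}$. Lindeberg's replacement argument [23] bounds the error per spin by $Cz^{-1/2}$, which is the size of the third moments summed along a row. Next replace $V$ by $V'$. Gaussian interpolation bounds this error by $o(1)$. The arcs now decouple.

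Let $D=x_{11}$ be the family of self-overlaps. For fixed $r$, the exponent on an arc is

$$\mathcal Y-\tfrac12\operatorname{Var}\mathcal Y+Kb\Big[\tfrac14\beta^2|D|_U^2+\tfrac12\beta^2h^2-\tfrac12\lambda|r|_U^2+O(\lambda^2)\Big].$$

Here $\mathcal Y$ is as in (15), with $\beta$ replaced by $\beta+\lambda/\beta$ and with $\Lambda_k=\big(\beta h\mathbb 1-\lambda(Ur)_k/(\beta h)\big)^2$.

Write $|D|_U^2=\max_d[2(d,D)_U-|d|_U^2]$. The variables $(r,d)$ range over a compact set whose dimension does not depend on $b$. A finite net and Gaussian concentration therefore move the maxima outside $\mathbb E\ln\int$, at a cost $o(b)$. For $\lambda=0$, (15) gives the limit $F_*$.

For $\lambda>0$, use in (15) the path $\pi'=(\beta^2\pi+2\lambda r)/(\beta^2+2\lambda)$. Up to $O(\lambda^2)$, the argument of $\Psi$ is the same as in $P(\pi,d)$. Expanding the quadratic term bounds the limit by

$$\max_{r,d}\,\inf_\pi\Big[P(\pi,d)-\frac\lambda2\int_0^1|\pi-r|_U^2\,dt\Big]+C\lambda^2 .$$

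If $F_*-F(d)\ge c_0$, the infimum is at most $F_*-c_0$. Otherwise Lemma 4 gives $P(r,d)\ge F(d)+c_0$. By Lipschitz continuity and (14), every nearly optimal $\pi$ then has $\int|\pi-r|_U^2\,dt\ge c$. Taking $\lambda$ small proves (16). The limits are uniform in $\sigma$, because at fixed $K$ these free energies are equicontinuous in $U$.

Now take $L=b$ in the perturbed model. Equations (13) and (16) give $\mathbb E_\mu\Xi/N\le-c+o(1)$.

We can also bound $\mathbb E_\mu\Xi$ from below. Integrate by parts on each bond that is present, and restore the law of that bond as in Lemma 3. The first sum in $\Xi$ then contributes $-\frac12\mathbb E_\mu|x_{12}|_U^2+o(1)$ per spin. In the second sum choose $r_k=\bar Q$ for block $k$. Lemmas 1 and 3 and (14) give

$$\frac{\mathbb E_\mu\Xi}N\ge-\tfrac12\mathbb E_\mu\overline{|Q-\bar Q|_U^2}-o(1)\ge-\tfrac12\mathbb E_\mu\Delta_b^2-o(1).$$

Thus $\mathbb E_\mu\Delta_b\ge\mathbb E_\mu\Delta_b^2\ge c$, and (12) applies. ∎

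### C. Instability of the replica symmetric solutions

We now prove Lemma 4. Fix $d$, and let the constant path $Q=(Q_k)$ attain $F_{\rm RS}(d)$. Put

$$\phi_k(H)=\ln\int e^{H\cdot S+\frac12\beta^2S^{\sf T}(U(d-Q))_kS}dS,\qquad H\sim\mathcal N(0,\Sigma_k),\qquad\Sigma_k=\beta^2\big((UQ)_k+h^2\mathbb 1\big).$$

Let $\hat Q_k=\mathbb E[\nabla\phi_k\nabla\phi_k^{\sf T}]\in\mathcal K$. The derivative of $P$ from $Q$ towards $\hat Q$ is $-\frac12\beta^2|Q-\hat Q|_U^2$, so $UQ=U\hat Q$. Since $P$ depends on $Q$ only through $UQ$, we may take $Q=\hat Q$.

For $0\preceq Q'\preceq Q$, consider the path equal to $Q'$ on $[0,\zeta)$ and to $Q$ afterwards. Its value is

$$P(Q,d)+\zeta\Big[\tfrac12\operatorname{av}\mathbb E\operatorname{Var}(\phi_k\mid H')-\tfrac14\beta^2\big(|Q|_U^2-|Q'|_U^2\big)\Big]+O(\zeta^2).\tag{17}$$

Here $H'$ is the part of $H$ with covariance $\beta^2((UQ')_k+h^2\mathbb 1)$. The remainder is uniform because $\phi_k$ is 1-Lipschitz.

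**Case (a).** We first bound $Q$ from below. Put $A_k=\beta\,\mathbb E\nabla^2\phi_k\succ0$, so that $\operatorname{tr}A_k=\beta(1-\operatorname{tr}Q_k)$. Projecting $\nabla\phi_k$ on linear functions of $H$ gives

$$Q_k\succeq A_k\big((UQ)_k+h^2\mathbb 1\big)A_k .$$

Multiply by $Q_k^{-1}$ and take the trace. Then symmetrize in $k,k'$, using $\|X\|^2+\|X'\|^2\ge2\operatorname{tr}XX'$. This gives

$$m\ge\operatorname{av}\sum_{k'}U_{kk'}\big\|Q_k^{-1/2}A_kQ_{k'}^{1/2}\big\|^2\ge|A|_U^2\ge\frac{(\operatorname{av}\operatorname{tr}A_k)^2}m .$$

Hence $\operatorname{av}\operatorname{tr}Q_k\ge\theta$, and $|Q|_U^2\ge\theta^2/m$.

The next step adapts Lemma 8 of Ref. [11] to matrices. The function $\phi_k$ is even, so its Hermite components $\phi_k^{(j)}$ have even degree. We have

$$\sum_jj\,\mathbb E(\phi_k^{(j)})^2=\mathbb E|\Sigma_k^{1/2}\nabla\phi_k|^2=\operatorname{tr}\Sigma_kQ_k .$$

Let $\Gamma_k$ be the part of this sum with $j\ge4$. Then $\operatorname{Var}\phi_k\le\frac12\operatorname{tr}\Sigma_kQ_k-\frac14\Gamma_k$. For $Q'=0$, the bracket in (17) is therefore at most $\frac14\beta^2h^2-\frac18\operatorname{av}\Gamma_k$.

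Since $h<1$, the vector $\Sigma_k^{1/2}\nabla\phi_k$ has length at most $\sqrt2\beta$. Its linear part is Gaussian, with mean square $\omega_k=\operatorname{tr}\Sigma_kQ_k-\Gamma_k$. Their difference has mean square $\Gamma_k$, so

$$\Gamma_k\ge\mathbb E\big(\sqrt{\omega_k/m}\,|Z|-\sqrt2\beta\big)_+^2 .$$

The right side is convex and increasing in $\omega_k$. Also $\operatorname{av}(\omega_k+\Gamma_k)\ge\beta^2\theta^2/m$, so one of the two averages is at least half of this. In either case $\operatorname{av}\Gamma_k\ge2\beta^2h_0^2$.

The bracket in (17) is thus at most $\frac14\beta^2(h^2-h_0^2)<0$. A small fixed $\zeta$ gives $F_{\rm RS}(d)-F(d)\ge c_0$ for every $d$.

**Case (b).** Let $d_0=\mathbb 1/m$ in every block. At $d_0$ the model in (15) is statistically invariant under rotations and under cyclic shifts of the blocks. Consider single-site terms of either of two kinds:

* continuous functions $f_k(S)$ with $|f_k|\le C$ and $\int f_k\,dS=0$;
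* $f_k=S^{\sf T}E_k\big(S-g/(\beta h)\big)$, with $E_k$ symmetric, $\|E_k\|\le C$ and $\operatorname{av}\operatorname{tr}E_k=0$.

By symmetry, $\sum_if_{k(i)}$ has mean zero. By Jensen's inequality, adding $t$ times this sum to the exponent cannot lower the left side of (15). That formula still applies, since only the $f_k$ and $\Lambda_k$ in it change.

Suppose $P(\pi,d_0)\le F(d_0)+\epsilon$. Let $\mathbb E_\pi$ denote averages in the one-spin problems that define $\Psi$. Then $0\le\epsilon+t\operatorname{av}\mathbb E_\pi f_k+Ct^2$ for $|t|\le1$, so

$$|\operatorname{av}\mathbb E_\pi f_k|\le C\sqrt\epsilon .\tag{18}$$

We first compare $d$ with $d_0$. Put $y_k=\frac12\beta^2(U(d-d_0))_k$, which is traceless. Jensen's inequality gives

$$P(\pi,d)-P(\pi,d_0)\le\operatorname{av}\ln\mathbb E_\pi e^{S^{\sf T}y_kS}-\tfrac14\beta^2|d-d_0|_U^2 .$$

Apply (18) to $f_k=e^{S^{\sf T}y_kS}/\int e^{S^{\sf T}y_kS}dS-1$ and let $\epsilon\to0$. This replaces $\mathbb E_\pi$ by the uniform average. Section I of the supplementary material shows that

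$$\ln\int e^{S^{\sf T}yS}dS\le\|y\|^2/\beta_m^2\qquad\text{for symmetric traceless }y.\tag{19}$$

Together with (14), this gives

$$F_*-F(d)\ge F(d_0)-F(d)\ge\tfrac14\beta^2(1-\beta^2/\beta_m^2)\,|d-d_0|_U^2 .\tag{20}$$

Next we show that there is a gap at $d_0$, following Toninelli's method [24]. Let $q$ minimize $P(q\mathbb 1,d_0)$ on $[0,1/m]$. It solves (5), and $q>0$. Use (17) with $Q=q\mathbb 1$ and $Q'=(q-t)\mathbb 1$. The Hermite expansion gives

$$\mathbb E\operatorname{Var}(\phi\mid H')=\beta^2mq\,t-\tfrac12\beta^4t^2\,\mathbb E\|\nabla^2\phi\|^2+o(t^2).$$

The bracket in (17) is then $\frac14\beta^2t^2(m-\beta^2\mathbb E\|\nabla^2\phi\|^2)+o(t^2)$. Below the AT line this is negative for small $t$. Hence $F(d_0)\le\min_qP(q\mathbb 1,d_0)-c$, and $c$ does not depend on $U$.

Now let $Q=\hat Q$ attain $F_{\rm RS}(d_0)$, and put $\epsilon=F_{\rm RS}(d_0)-F(d_0)$. Use (18) with $\pi=Q$ and $E_k=Q_k-q'\mathbb 1$, where $q'=\operatorname{av}\operatorname{tr}Q_k/m$. Since $\mathbb E_\pi f_k=\operatorname{tr}E_kQ_k$, we get $\operatorname{av}\|Q_k-q'\mathbb 1\|^2\le C\sqrt\epsilon$. Lipschitz continuity gives $\epsilon\ge c-C\epsilon^{1/4}$, so $\epsilon$ is bounded below.

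By Lipschitz continuity in $d$, we conclude that $F_{\rm RS}(d)-F(d)\ge c-C|d-d_0|_U$. This and (20) prove Lemma 4. ∎

## V. Survival of the AT line beyond σ = 2/3

We now prove the theorem. Fix $K$ as in Proposition 2, and take $\ell$ large. Then $b$ is large and $b^{2\sigma}\ge\ell$.

The intervals $[\sigma^k,\sigma^{k/2}]$, $k\ge1$, cover $(0,\sqrt\sigma]$. For large $N$ we can therefore choose $k$ and $\varrho\in[\sigma,\sqrt\sigma]$ with $\varrho^k=\ln b/\ln N$. Put $R_j=\lfloor b^{\varrho^{-j}}\rfloor$, so that $R_0=b$ and $R_k=N$. Successive scales satisfy the hypotheses of Proposition 1.

We claim that

$$s(R_j)\ge\prod_{i\le j}\frac1{\ln R_i}\ge\exp\big[-C(\ln\ln R_j)^2\big].$$

The second inequality holds because $j+1\le C\ln\ln R_j$. The first holds at $j=0$ by Proposition 2. It passes from $j$ to $j+1$ by Proposition 1, since for large $b$ the error $CR_{j+1}^{-c}$ is less than half the main term.

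Finally, consider the physical model, with $W=0$ and $n=0$, and take the whole ring as the window. Then $\Delta_N=0$. Equation (9) holds also for $n=0$, and gives $\varepsilon_N^2\le C(\chi_{\rm SG}/N)^{1/2}$. Jensen's inequality and Lemma 3 give

$$\exp\big[-C(\ln\ln N)^2\big]\le s(N)\le\mathbb EO_N\le C\big[\eta_N+(\chi_{\rm SG}/N)^{1/4}\big]^{1/4}.$$

Since $\eta_N$ decays as a power of $N$, this proves (6). ∎

To compare with Ref. [8], let $h_{\rm AT}(T;\sigma,\ell)$ be the supremum of the fields at which $\chi_{\rm SG}$ is unbounded in $N$. Take any compact interval in $(1/2,1)$ with $2/3$ in its interior, and any $T<T_c$. By part (a), at every sufficiently large fixed $\ell$,

$$\inf_\sigma h_{\rm AT}(T;\sigma,\ell)\ge h_0/2>0 .$$

This excludes $h_{\rm AT}^2\sim2/3-\sigma$ for these models.

The field $h_0$ is very small, but part (b) gives much more. For Heisenberg spins and $\frac{\sqrt3}2T_c<T<T_c$,

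$$\liminf_{\ell\to\infty}\ \inf_\sigma h_{\rm AT}(T;\sigma,\ell)\ge h_{\rm AT}^{\rm MF}(T).$$

The right side is the mean-field line, whose amplitude in Eq. (1) is $12/5$. The corresponding bound holds for XY spins at $T>T_c/\sqrt2$, and for Ising spins at all $T<T_c$.

## VI. Summary and conclusions

At large finite connectivity, the power-law diluted Heisenberg spin glass has a transition in a random field for every $1/2<\sigma<1$. In the ordered region $\chi_{\rm SG}$ grows as $N^{1-o(1)}$, whereas it would stay bounded if the field destroyed the transition. The value $\sigma=2/3$ plays no role in the proof.

Three questions remain open. We have not proved that $\chi_{\rm SG}/N$ stays bounded away from zero. We have not reached the small coordination numbers used in simulations, although large $\ell$ is needed only to start the induction. Finally, the proof uses long bonds at every scale, so it does not decide the question for short-range models. It shows that the absence of an AT line is not a general property of the long-range models used as their proxy below six dimensions.

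## Supplementary material

### I. Proof of Eq. (19)

For $m=1$, $y=0$. For $m=2$, the integral is the Bessel function $I_0(a)\le e^{a^2/4}$, where $\|y\|^2=2a^2$.

For $m=3$, write $\|y\|^2=3a^2/2$. The moments of $S^{\sf T}yS$ are positive multiples of those of $g^{\sf T}yg$, with $g$ a standard Gaussian vector. They are therefore polynomials with nonnegative coefficients in the $t_j=\operatorname{tr}y^j$.

We have $t_1=0$ and $t_j=\frac12t_2t_{j-2}+\frac13t_3t_{j-3}$. At fixed $t_2$, every moment is thus largest when $t_3$ is largest, namely for $y=a\operatorname{diag}(1,-\frac12,-\frac12)$.

In that case $S^{\sf T}yS/a$ is bounded by one in modulus. Its second, third and fourth moments are $1/5$, $2/35$ and $3/35$. Hence

$$\int e^{S^{\sf T}yS}dS\le1+\frac{a^2}{10}+\frac{a^3}{105}+\frac3{35}\sum_{j\ge4}\frac{a^j}{j!}.$$

Remove the odd powers using

$$\frac{a^3}{105}\le\frac{a^2}{40}+\frac{a^4}{1000},\qquad\frac{a^{2j+1}}{(2j+1)!}\le\frac12\frac{a^{2j}}{(2j)!}+\frac35\frac{a^{2j+2}}{(2j+2)!}\quad(j\ge2).$$

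The coefficient of $a^2$ becomes $1/8$, and that of $a^4$ is less than $1/128$. For $j\ge3$, the coefficient of $a^{2j}$ is $0.18/(2j)!\le1/(8^jj!)$. The integral is therefore at most $e^{a^2/8}=e^{\|y\|^2/12}$.

### II. High temperature

This is a standard percolation argument. Write each bond weight as $e^{-\beta|J_{ij}|}(1+f_{ij})$, with $0\le f_{ij}\le e^{2\beta|J_{ij}|}-1$. Expand the product, and call a bond open when it carries the factor $f_{ij}$.

In two independent copies, the bonds open in at least one copy are dominated by independent percolation with probabilities $\min\{1,4\beta|J_{ij}|\}$. Exchanging the two copies on the cluster of $i$ preserves the weight. The covariance of $S_i$ and $S_j$ therefore has norm at most twice the probability that $i$ and $j$ are connected.

Since $\sum_j\mathbb E|J_{ij}|\le\sqrt z$, a sum over self-avoiding paths gives $\chi_{\rm SG}\le4/(1-4\beta\sqrt z)$ for $T>4\sqrt z$, in any field.
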